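\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\Cor}{{\rm Cor}}
\newcommand{\ur}{{\rm ur}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}

\begin{document}
\title[Cyclotomic groups whose higher cohomology does not lift]{Cyclotomic pro-$p$-groups whose higher cohomology does not lift modulo $p^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

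\begin{abstract}
Let $p$ be a prime number. The Smoothness Theorem announced by C. De Clercq and M. Florence asserts that if the mod $p$ cohomology classes of degree 1 of all open subgroups of a profinite group lift modulo $p^2$, then so do the classes of every degree. We show that this is false for all odd $p$. It fails in each degree greater than 1, even if all open subgroups have torsion-free abelianization, and even if the coefficients may be twisted by a character that depends on the class.
\end{abstract}
\maketitle

\section{Introduction}
By Kummer theory, every Galois cohomology class of degree 1 with coefficients in $\mu_p$ lifts to a class with coefficients in $\mu_{p^r}$. The corresponding statement in higher degrees is much deeper. Taken over all fields, it is equivalent to the Bloch--Kato conjecture. (See \cite{Me} for $p=2$ and \cite{Gi} for arbitrary $p$.) It is therefore natural to ask whether lifting in degree 1 forces lifting in all degrees for purely group-theoretic reasons.

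In what follows $p$ is a prime number, and all homomorphisms of profinite groups are continuous. For a field $K$ of characteristic 0, we write $G_K$ for its absolute Galois group, $\chi\colon G_K\to\Z_p^\times$ for the cyclotomic character, and $H^i(K,-)$ for the cohomology of $G_K$. We write $K(p)$ for the maximal Galois pro-$p$-extension of $K$, and we put $G_K(p)=\Gal(K(p)/K)$. The following is the norm residue theorem. It is Kummer theory for $i=1$, it is due to A. S. Merkurjev and A. A. Suslin for $i=2$, and it is due to M. Rost and V. Voevodsky in general.

\begin{thm}[{\cite{MS}, \cite{Vo}}]
\label{thm:NR}
Let $K$ be a field of characteristic 0 and let $i,r\geq 1$. The Galois symbol $K^M_i(K)/p^r\to H^i(K,\mu_{p^r}^{\otimes i})$ is an isomorphism. Consequently the reduction map $H^i(K,\mu_{p^r}^{\otimes i})\to H^i(K,\mu_p^{\otimes i})$ is surjective.
\end{thm}

Now let $G$ be a pro-$p$-group and let $\theta\colon G\to 1+p\Z_p$ be a character. Let $\Z/p^r(\theta)$ be the group $\Z/p^r$ with $G$ acting through $\theta$. When no character is indicated, the action is trivial. Following C. De Clercq and M. Florence \cite{DF1}, for $i,e\geq 1$ we say that the pair $(G,\theta)$ is {\it $(i,e)$-cyclotomic} if
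\[
H^i(U,\Z/p^{e+1}(\theta^i))\longrightarrow H^i(U,\Z/p)
\]
is surjective for every open subgroup $U$ of $G$. We say that it is {\it $(i,\infty)$-cyclotomic} if this holds for all $e$. For pro-$p$-groups, the lifting part of their Smoothness Conjecture reads as follows.

\begin{conj}[{see \cite[Conjecture 14.25]{DF0}}]
\label{conj:lifting}
Let $1\leq e\leq\infty$. A $(1,e)$-cyclotomic pair is $(i,e)$-cyclotomic for every $i\geq 1$.
\end{conj}

For $p$ odd and $e=\infty$, this was proved by C. Quadrelli for $p$-adic analytic groups \cite[Theorem 1.1]{Qu}, and by I. Snopce and P. Zalesskii for right-angled Artin pro-$p$-groups \cite{SZ}. (See also \cite{QW}.) In \cite[Theorem 2.1]{DF3} the case $e=1$ is stated for all $p$ and all profinite groups under the name of the Smoothness Theorem, and a new proof of Theorem~\ref{thm:NR} is deduced from it.

We show that for odd $p$ this statement is incorrect, and that Conjecture~\ref{conj:lifting} fails for every $e$. Our examples lift in all degrees except one, and in that degree we can prescribe the power of $p$ at which lifting stops.

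\begin{thm}
\label{thm:main}
Let $p$ be an odd prime, let $n\geq 2$ be a divisor of $p-1$, and let $s\geq 1$. There is a field $F$ of characteristic 0 such that the group $G=G_F(p)$ has the following property. For integers $i,e\geq 1$, the pair $(G,1)$ is $(i,e)$-cyclotomic if and only if $i\not=n$ or $e<s$.
\end{thm}

The choice $n=2$, $s=1$ is available for every odd $p$. It gives a pair which is $(1,\infty)$-cyclotomic but not $(2,1)$-cyclotomic. In terms of embedding problems, every cyclic extension of degree $p$ of every finite subextension of $F(p)/F$ lies in a $\Z_p$-extension, and yet the Bockstein map $H^2(G,\Z/p)\to H^3(G,\Z/p)$ is non-zero. The choice $n=p-1$, $s=1$ shows that lifting in all degrees less than $p-1$ does not imply lifting in degree $p-1$.

There is a second form of the Smoothness Theorem in \cite{DF3}, for the smooth profinite groups of \cite{DF1}. In that form no character is fixed in advance, and the lift of the coefficients may depend on the class to be lifted. This freedom does not repair the statement.

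\begin{cor}
\label{cor:no twist}
Let $p$ be an odd prime and let $i\geq 2$. There are a pro-$p$-group $P$ and a class $c\in H^i(P,\Z/p)$ with the following properties.
\begin{enumerate}
\item The pair $(P,1)$ is $(1,\infty)$-cyclotomic, and every open subgroup of $P$ has torsion-free abelianization.
\item There is no $P$-module $T$ with underlying group $\Z/p^2$ such that $c$ lies in the image of $H^i(P,T)\to H^i(P,\Z/p)$.
\end{enumerate}
\end{cor}

Our method needs a non-trivial subgroup of $\F_p^\times$, and we do not settle the case $p=2$. Theorem~\ref{thm:NR} itself is of course not in question, and we use it. The counterexample in degree 2 and Corollary~\ref{cor:no twist} need it only in degrees 1 and 2.

The approach of \cite{DF3} is to construct a versal class in the Hochschild cohomology of a group scheme over $\Z$, to lift it after a base change, and then to descend the lift. We do not examine that argument here. Instead we compute with the maximal pro-$p$ Galois group of a field which does {\it not} contain $\mu_p$.

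Our field $F$ is complete for a real valuation with residue field $\F_p$, and its cyclotomic character is unramified. The action of $\Gal(F(\mu_p)/F)$ forces each character of order $p$ to come from a principal unit. Principal units are norms from unramified extensions. Hence each such character is a corestriction from a field containing as many $p$-power roots of unity as we like, and so it lifts (see Proposition~\ref{prop:lifting}). In degree $n=[F(\mu_p):F]$ the module $\mu_p^{\otimes n}$ is trivial, and there is a symbol which is detected by the valuation. This symbol lifts to $\mu_{p^r}^{\otimes n}$ but to no other unramified twist of $\Z/p^r$ (see Proposition~\ref{prop:obstruction}). It remains to see that the symbol comes from $G_F(p)$, although its entries do not. This holds because the completion of $F(p)$ is a perfectoid field (see Proposition~\ref{prop:inflation}).

\section{Review of cyclotomic pairs}
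This section contains the three group-theoretic facts that we need. The first two are well known. They belong to the theory of absolutely torsion-free pro-$p$-groups, which goes back to T. W\"urfel \cite{Wu}. We give the short proofs.

\begin{lem}
\label{lem:Zp}
Let $G$ be a pro-$p$-group. The following statements are equivalent:
\begin{enumerate}
\item The pair $(G,1)$ is $(1,\infty)$-cyclotomic.
\item For each open subgroup $U$ and each $r\geq 1$, every homomorphism $U\to\Z/p^r$ lifts to a homomorphism $U\to\Z_p$.
\end{enumerate}
If they hold, then every open subgroup of $G$ has torsion-free abelianization.
\end{lem}
\begin{proof}
Clearly (2) implies (1). Assume (1). It suffices to lift each $f\colon U\to\Z/p^r$ to $\Z/p^{r+1}$, and we do this by induction on $r$. The case $r=1$ is contained in (1). Let $r>1$. By (1) there is $h\colon U\to\Z/p^{r+1}$ which agrees with $f$ modulo $p$. Then $f-h\equiv pf'\pmod{p^r}$ for a homomorphism $f'\colon U\to\Z/p^{r-1}$. By induction $f'$ has a lift $f''\colon U\to\Z/p^r$, and $h+pf''$ lifts $f$.

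By (2), the homomorphisms to $\Z_p$ separate the elements of the abelianization of $U$. This gives the last assertion.
\end{proof}

\begin{lem}
\label{lem:product}
If $(G,1)$ is $(1,\infty)$-cyclotomic, then so is $(G\times\Z_p,1)$.
\end{lem}
\begin{proof}
Let $W$ be an open subgroup of $G\times\Z_p$. Let $U$ be its image in $G$, and write $W\cap\Z_p=p^r\Z_p$. There is a homomorphism $f\colon U\to\Z/p^r$ such that
\[
W=\{(u,z)\in U\times\Z_p : z\equiv f(u)\bmod p^r\}.
\]
By Lemma~\ref{lem:Zp}, $f$ has a lift $\tilde f\colon U\to\Z_p$. The map $(u,z)\mapsto(u,z-\tilde f(u))$ is an isomorphism from $W$ onto $U\times p^r\Z_p$. A homomorphism from this product to $\Z/p$ lifts to $\Z_p$, because its restriction to each factor does.
\end{proof}

We denote by $\beta$ the Bockstein map of the sequence of trivial modules $0\to\Z/p\to\Z/p^2\to\Z/p\to 0$.

\begin{lem}
\label{lem:twist}
Let $G$ be a pro-$p$-group and let $\alpha\in H^2(G,\Z/p)$ satisfy $\beta(\alpha)\not=0$. Let $i\geq 2$, let $P=G\times\Z_p^i$, and let $x_1,\ldots,x_i\in H^1(P,\Z/p)$ be the coordinates of $\Z_p^i$ modulo $p$. Put
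\[
y=x_3\cup\cdots\cup x_i,\qquad c=(\alpha+x_1\cup x_2)\cup y\in H^i(P,\Z/p),
\]
where $y=1$ if $i=2$. Then for every $P$-module $T$ with underlying group $\Z/p^2$, the class $c$ does not lift to $H^i(P,T)$.
\end{lem}
\begin{proof}
Since $P$ is a pro-$p$-group, it acts on $T$ through $1+p\eta$ for some $\eta\in H^1(P,\Z/p)$. The coboundary of an inhomogeneous $i$-cochain $f$ with values in $T$ differs from its coboundary for the trivial action by $p\,\eta(g_0)f(g_1,\ldots,g_i)$. Hence $c$ lifts to $H^i(P,T)$ if and only if
\[
\beta(c)+\eta\cup c=0.
\]
Suppose that this holds. We have $\beta(x_j)=0$ for all $j$, so $\beta(c)=\beta(\alpha)\cup y$. Write $\eta=\eta_0+\sum_j a_jx_j$ with $\eta_0\in H^1(G,\Z/p)$ and $a_j\in\Z/p$. By the K\"unneth formula, $H^*(P,\Z/p)$ is a free $H^*(G,\Z/p)$-module on the square-free monomials in the $x_j$. In $\beta(c)+\eta\cup c$ the coefficient of $x_1\cup x_2\cup y$ is $\eta_0$, and the coefficient of $y$ is $\beta(\alpha)+\eta_0\cup\alpha$. Both vanish, so $\beta(\alpha)=0$. This is a contradiction.
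\end{proof}

\section{Valued fields with unramified cyclotomic character}
\label{sec:fields}
From now on $p$ is odd. By a {\it complete field} we mean a field $K$ of characteristic 0 which is complete for a valuation $v\colon K^\times\to\R$ with $v(p)=1$. The valuation extends uniquely to an algebraic closure of $K$, and the extension is invariant under $G_K$. For a valued field $L$ we write $\sO_L$, $\fm_L$ and $\Gamma_L$ for its valuation ring, maximal ideal and value group. The elements of $1+\fm_L$ are the {\it principal units}.

A finite extension of $K$ is {\it unramified} if its residue extension is separable of the same degree. Such an extension has value group $\Gamma_K$. A character of $G_K$ is {\it unramified} if the fixed field of its kernel is a union of finite unramified extensions.

\begin{defn}
A complete field $K$ is {\it admissible} if its residue field is perfect and the cyclotomic character $\chi\colon G_K\to\Z_p^\times$ is unramified.
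\end{defn}

A finite extension of an admissible field is admissible.

\begin{lem}
\label{lem:field}
Let $n$ be a positive divisor of $p-1$ and let $s\geq 1$. There is an admissible field $F$ with the following properties.
\begin{enumerate}
\item $\Gamma_F=\frac{1}{p-1}\Z[1/p]\oplus\Z\tau_1\oplus\cdots\oplus\Z\tau_n$ for some non-zero $\tau_1,\ldots,\tau_n\in\R$.
\item $[F(\mu_p):F]=n$.
\item $\chi^n(G_F)=1+p^s\Z_p$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\Q_p^{\ur}$ be the maximal unramified extension of $\Q_p$, and let $\Omega=\Q_p^{\ur}(\mu_{p^\infty})$. Since $\Q_p(\mu_{p^\infty})/\Q_p$ is totally ramified, we have
\[
\Gal(\Omega/\Q_p)=\hat\Z\times\Z_p^\times.
\]
Here $1\in\hat\Z$ is the Frobenius automorphism of $\Q_p^{\ur}$, and the second projection is $\chi$. Choose a root of unity $\xi\in\Z_p^\times$ of order $n$, and put
\[
g=\xi(1+p^s),\qquad \gamma=(1,g)\in\Gal(\Omega/\Q_p).
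\]
Let $k\subseteq\Omega$ be the fixed field of $\gamma$. The first projection maps the closed subgroup generated by $\gamma$ isomorphically onto $\hat\Z$. Therefore $k\cap\Q_p^{\ur}=\Q_p$ and $k\Q_p^{\ur}=\Omega$. It follows that $k$ has residue field $\F_p$ and that $\Gamma_k=\Gamma_\Omega=\frac{1}{p-1}\Z[1/p]$.

Choose real numbers $\tau_1,\ldots,\tau_n$ such that $1,\tau_1,\ldots,\tau_n$ are linearly independent over $\Q$. We extend $v$ to the rational function field $k(t_1,\ldots,t_n)$ by the rule
\[
v\Big(\sum c_{j_1,\ldots,j_n}t_1^{j_1}\cdots t_n^{j_n}\Big)=\min\big(v(c_{j_1,\ldots,j_n})+j_1\tau_1+\cdots+j_n\tau_n\big),
\]
and we let $F$ be the completion. In a non-zero polynomial the minimum is attained by exactly one term. Hence the residue field of $F$ is $\F_p$, and (1) holds.

The field $F\Omega=F\Q_p^{\ur}$ is obtained from $F$ by adjoining all roots of unity of order prime to $p$. It is therefore unramified over $F$. It contains $\mu_{p^\infty}$, so $F$ is admissible. Because $F$ has residue field $\F_p$, the group $\Gal(F\Omega/F)$ is topologically generated by an element which acts as the Frobenius automorphism on $\Q_p^{\ur}$. This element fixes $k$, so it acts on $\Omega$ as $\gamma$. Thus $\chi(G_F)$ is topologically generated by $g$. The order of $g$ modulo $p$ is $n$, which gives (2). Since $p\nmid n$, the element $g^n=(1+p^s)^n$ topologically generates $1+p^s\Z_p$, which gives (3).
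\end{proof}

\section{The surjectivity of a corestriction map}
We begin with a standard consequence of Hensel's lemma.

\begin{lem}
\label{lem:norm}
Let $K$ be a complete field and let $L/K$ be a finite unramified extension. Every principal unit of $K$ is a norm from $L$.
\end{lem}
\begin{proof}
The residue extension is separable, so there is $w\in\sO_L$ of trace 1. Let $u\in 1+\fm_K$. The polynomial $f(X)=N_{L/K}(1+wX)-u\in\sO_K[X]$ satisfies $f(0)\in\fm_K$ and $f'(0)=1$. Hence it has a root in $\fm_K$.
\end{proof}

In the next proof we use the action of $\Gal(K(\mu_p)/K)$ on Kummer classes. This is the classical way to study $p$-extensions of a field without $p$-th roots of unity. (See for example \cite{MW}.)

\begin{lem}
\label{lem:cor}
Let $K$ be a complete field with perfect residue field, and let $K'=K(\mu_p)$. Let $i\geq 1$. Assume that $[K':K]$ does not divide $i$, or that $i>\dim_{\F_p}\Gamma_{K'}/p\Gamma_{K'}$. Then for every finite unramified extension $L/K'$ the map
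\[
\Cor_{L/K}\colon H^i(L,\Z/p)\longrightarrow H^i(K,\Z/p)
\]
is surjective.
\end{lem}
\begin{proof}
Let $\Delta=\Gal(K'/K)$, and let $\omega\colon\Delta\to\F_p^\times$ be the injective character induced by $\chi$. Fix a primitive $p$-th root of unity, and use it to identify $\mu_p$ with $\Z/p$ over $K'$. For $a\in K'^\times$ let $(a)\in H^1(K',\Z/p)$ be the Kummer class of $a$. The Kummer map to $H^1(K',\mu_p)$ is $\Delta$-equivariant. Hence the natural action of $\Delta$ on $H^1(K',\Z/p)$ is given by
\begin{equation}
\label{eq:action}
\sigma\cdot(a)=\omega(\sigma)^{-1}(\sigma a).
\end{equation}

Let $J\subseteq H^*(K',\Z/p)$ be the ideal generated by the classes $(u)$ with $u\in 1+\fm_{K'}$. It is homogeneous and stable under $\Delta$. Let $Q^*=H^*(K',\Z/p)/J$. The residue field of $K'$ is perfect, so every unit of $K'$ is the product of a $p$-th power and a principal unit. Thus the image of $(a)$ in $Q^1$ depends only on $v(a)$, and $Q^1$ is a quotient of $\Gamma_{K'}/p\Gamma_{K'}$. Since $v(\sigma a)=v(a)$, formula (\ref{eq:action}) shows that $\Delta$ acts on $Q^1$ through $\omega^{-1}$.

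By Theorem~\ref{thm:NR} in degree $i$, and because $p$ is odd, the cup product gives a surjection $\bigwedge^iQ^1\to Q^i$. If $i>\dim_{\F_p}\Gamma_{K'}/p\Gamma_{K'}$, then $Q^i=0$. If $[K':K]$ does not divide $i$, then $\Delta$ acts on $Q^i$ through the non-trivial character $\omega^{-i}$. In both cases $(Q^i)^\Delta=0$.

Now let $x\in H^i(K,\Z/p)$. The class $\Res_{K'/K}(x)$ is fixed by $\Delta$, so it lies in $J$. We write
\[
\Res_{K'/K}(x)=\sum_j(u_j)\cup y_j,\qquad u_j\in 1+\fm_{K'},\quad y_j\in H^{i-1}(K',\Z/p).
\]
By Lemma~\ref{lem:norm}, $u_j=N_{L/K'}(w_j)$ for some $w_j\in L^\times$. Put $z=\sum_j(w_j)\cup\Res_{L/K'}(y_j)$. The projection formula gives $\Cor_{L/K'}(z)=\Res_{K'/K}(x)$. Therefore $\Cor_{L/K}(z)=[K':K]\,x$. Since $[K':K]$ is prime to $p$, the class $x$ is a corestriction from $L$.
\end{proof}

\begin{prop}
\label{prop:lifting}
Let $K$ be an admissible field and let $\psi\colon G_K\to 1+p\Z_p$ be an unramified character. Let $i\geq1$. Assume that $[K(\mu_p):K]$ does not divide $i$, or that $i>\dim_{\F_p}\Gamma_K/p\Gamma_K$. Then for every $r\geq 1$ the map
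\[
H^i(K,\Z/p^r(\psi))\longrightarrow H^i(K,\Z/p)
\]
is surjective.
\end{prop}
\begin{proof}
Both $\chi$ and $\psi$ are unramified. Hence there is a finite unramified extension $L/K$ such that both are trivial modulo $p^r$ on $G_L$. Then $K(\mu_p)\subseteq L$, and $K(\mu_p)$ has value group $\Gamma_K$.

Let $x\in H^i(K,\Z/p)$. By Lemma~\ref{lem:cor}, $x=\Cor_{L/K}(z)$ for some $z\in H^i(L,\Z/p)$. The $G_L$-modules $\Z/p^r(\psi)$ and $\mu_{p^r}^{\otimes i}$ are isomorphic, since both are trivial. By Theorem~\ref{thm:NR} in degree $i$, the class $z$ has a lift $\tilde z\in H^i(L,\Z/p^r(\psi))$. Then $\Cor_{L/K}(\tilde z)$ is a lift of $x$.
\end{proof}

\section{An obstruction to lifting}
We now turn to degrees which are divisible by $[K(\mu_p):K]$. We use the familiar map from Milnor $K$-theory to the exterior algebra of the value group. (Compare \cite{Wa}.)

\begin{prop}
\label{prop:obstruction}
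Let $K$ be an admissible field and let $\psi\colon G_K\to 1+p\Z_p$ be an unramified character. Let $n,r\geq 1$. Assume that $[K(\mu_p):K]$ divides $n$, and that there is a surjective homomorphism $\rho\colon\Gamma_K\to\Z^n$. If the map
\[
H^n(K,\Z/p^r(\psi))\longrightarrow H^n(K,\Z/p)
\]
is surjective, then $\psi\equiv\chi^n\pmod{p^r}$.
\end{prop}
\begin{proof}
Choose a finite unramified Galois extension $L/K$ such that $\chi$ and $\psi$ are trivial modulo $p^r$ on $G_L$. Then $\Gamma_L=\Gamma_K$. For $a_1,\ldots,a_n\in L^\times$ we put
\[
D(a_1,\ldots,a_n)=\det\big(\rho(v(a_1)),\ldots,\rho(v(a_n))\big)\in\Z.
\]
If $a,b\in L^\times$ and $a+b=1$, then $v(a)=0$, or $v(b)=0$, or $v(a)=v(b)$. So the multilinear map $D$ satisfies the Steinberg relation, and it defines a homomorphism $K^M_n(L)\to\Z$. This homomorphism is invariant under $\Gal(L/K)$ because $v$ is. By Theorem~\ref{thm:NR} in degree $n$, we obtain $\Gal(L/K)$-invariant homomorphisms
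\[
D_q\colon H^n(L,\mu_q^{\otimes n})\longrightarrow\Z/q,\qquad q=p,\ p^r.
\]
They are compatible with reduction modulo $p$, since reduction takes the symbol of $a_1,\ldots,a_n$ modulo $p^r$ to the symbol of $a_1,\ldots,a_n$ modulo $p$.

Choose a primitive $p^r$-th root of unity $\zeta_{p^r}$, and put $\zeta_p=\zeta_{p^r}^{p^{r-1}}$. Let $\iota_q\colon\Z/q(\psi)\to\mu_q^{\otimes n}$ send $1$ to $\zeta_q^{\otimes n}$. These maps are isomorphisms of $G_L$-modules, and they are compatible with reduction. For $\sigma\in G_K$ we have
\begin{equation}
\label{eq:iota}
\sigma\circ\iota_q=\chi(\sigma)^n\psi(\sigma)^{-1}\,\iota_q\circ\sigma.
\end{equation}
This holds on the modules, and hence on their cohomology over $L$. By assumption $\chi^n\equiv\psi\equiv 1\pmod p$. So $\iota_p\colon\Z/p\to\mu_p^{\otimes n}$ is an isomorphism of $G_K$-modules.

Choose $t_1,\ldots,t_n\in K^\times$ such that $\rho(v(t_1)),\ldots,\rho(v(t_n))$ is the standard basis of $\Z^n$. Let $\alpha\in H^n(K,\Z/p)$ be the class for which $\iota_p(\alpha)$ is the Galois symbol of $t_1,\ldots,t_n$. By assumption $\alpha$ has a lift $\tilde\alpha\in H^n(K,\Z/p^r(\psi))$. Put
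\[
x=\iota_{p^r}(\Res_{L/K}(\tilde\alpha))\in H^n(L,\mu_{p^r}^{\otimes n}).
\]
Then $D_{p^r}(x)\equiv D(t_1,\ldots,t_n)=1\pmod p$, so $D_{p^r}(x)$ is a unit of $\Z/p^r$. Let $\sigma\in G_K$. The class $\Res_{L/K}(\tilde\alpha)$ is fixed by $\sigma$, so (\ref{eq:iota}) gives $\sigma x=\chi(\sigma)^n\psi(\sigma)^{-1}x$. Hence
\[
D_{p^r}(x)=D_{p^r}(\sigma x)=\chi(\sigma)^n\psi(\sigma)^{-1}D_{p^r}(x).
\]
We conclude that $\psi(\sigma)\equiv\chi(\sigma)^n\pmod{p^r}$.
\end{proof}

\section{The vanishing of cohomology over the maximal $p$-extension}
So far we have worked with absolute Galois groups. To pass to $G_K(p)$ we need the cohomology of $K(p)$ to vanish. We prove this by showing that cyclic extensions of degree $p$ supply approximate $p$-th roots. This is close in spirit to the Artin--Schreier theory in characteristic 0 of \cite{MaWh}.

\begin{lem}
\label{lem:Frobenius}
Let $K$ be a complete field whose value group is dense in $\R$, and let $M=K(p)$. Then every element of $\sO_M/p\sO_M$ is a $p$-th power.
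\end{lem}
\begin{proof}
Let $\zeta$ be a primitive $p$-th root of unity. Put $M'=M(\zeta)$, $\Delta=\Gal(M'/M)$, $m=|\Delta|$ and $\lambda=\zeta-1$. We have $v(\lambda)=1/(p-1)$. Since $p$ is odd, $p\in\lambda^2\sO_{M'}$. For $\sigma\in\Delta$ choose positive integers $\omega_\sigma$ and $c_\sigma$ such that
\[
\sigma\zeta=\zeta^{\omega_\sigma},\qquad m\,c_\sigma\,\omega_\sigma\equiv 1\pmod p.
\]
Then $\sigma\lambda\equiv\omega_\sigma\lambda\pmod{\lambda^2\sO_{M'}}$.

The field $M$ has no cyclic extension of degree $p$, and $m$ is prime to $p$. Hence $H^1(M',\Z/p)^\Delta=H^1(M,\Z/p)=0$. By Kummer theory, as in (\ref{eq:action}), this means the following. If $u\in M'^\times$ and $\sigma u\equiv u^{\omega_\sigma}$ modulo $p$-th powers for all $\sigma\in\Delta$, then $u$ is a $p$-th power in $M'$.

Let $a\in\sO_M$, and consider
\[
u_a=\prod_{\sigma\in\Delta}\sigma(1+\lambda a)^{c_\sigma}.
\]
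The element $\sum_\sigma c_\sigma\sigma\in\F_p[\Delta]$ is the idempotent of the character $\sigma\mapsto\omega_\sigma$. Therefore $u_a$ satisfies the condition above, and it is a $p$-th power. Moreover
\[
u_a\equiv 1+\lambda a\sum_\sigma c_\sigma\omega_\sigma\equiv 1+\lambda a\pmod{\lambda^2\sO_{M'}}.
\]
In particular $u_a$ is a unit, so we can write $u_a=(1+y_a)^p$ with $y_a\in\sO_{M'}$. Since $(1+y_a)^p\equiv 1+y_a^p$ modulo $p$, we get
\begin{equation}
\label{eq:root}
y_a^p\equiv\lambda a\pmod{\lambda^2\sO_{M'}}.
\end{equation}
By (\ref{eq:root}) for $a$ and for $1$, we have $v(y_a)\geq v(y_1)=v(\lambda)/p$, and $b=y_a/y_1\in\sO_{M'}$ satisfies $b^p\equiv a\pmod{\lambda\sO_{M'}}$. Put $a_0=m^{-1}\sum_\sigma\sigma b\in\sO_M$. Then
\[
a_0^p\equiv m^{-p}\sum_\sigma\sigma(b^p)\equiv m^{1-p}a\equiv a\pmod{\lambda\sO_{M'}}.
\]

Since $\Gamma_K$ is dense, there is $\varpi\in K$ with $0<p\,v(\varpi)\leq v(\lambda)$. We have shown that every $a\in\sO_M$ can be written as $a_0^p+\varpi^pa'$ with $a_0,a'\in\sO_M$. We apply this to $a'$ and continue. After $N$ steps, where $Np\,v(\varpi)\geq 1$, we obtain $a_0,\ldots,a_{N-1}\in\sO_M$ with
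\[
a\equiv\sum_{j=0}^{N-1}\varpi^{jp}a_j^p\equiv\Big(\sum_{j=0}^{N-1}\varpi^ja_j\Big)^p\pmod{p\sO_M}.\qedhere
\]
\end{proof}

We need the following form of the tilting theorem for perfectoid fields, which extends work of J.-M. Fontaine and J.-P. Wintenberger.

\begin{thm}[{\cite[Definition 3.1 and Theorem 3.7]{Sc}}]
\label{thm:tilting}
Let $C$ be a complete field whose valuation is not discrete. Assume that every element of $\sO_C/p\sO_C$ is a $p$-th power. Then $G_C$ is isomorphic to the absolute Galois group of a field of characteristic $p$.
\end{thm}

\begin{prop}
\label{prop:inflation}
Let $K$ be a complete field whose value group is dense in $\R$. Let $U$ be an open subgroup of $G_K(p)$ with fixed field $E$, and let $A$ be a finite $U$-module of $p$-power order. Then the inflation map $H^i(U,A)\to H^i(E,A)$ is an isomorphism for every $i\geq 0$.
\end{prop}
\begin{proof}
Let $M=K(p)$ and let $C$ be its completion. Then $\sO_C/p\sO_C=\sO_M/p\sO_M$. By Lemma~\ref{lem:Frobenius}, we may apply Theorem~\ref{thm:tilting} to $C$. The field $M$ is henselian, being algebraic over $K$. So $G_M\simeq G_C$ by Krasner's lemma. The absolute Galois group of a field of characteristic $p$ has cohomological $p$-dimension at most 1 (\cite[Chapter II, \S 2.2, Proposition 3]{Se}). Hence $H^j(M,A)=0$ for $j\geq 2$. We also have $H^1(M,A)=0$, because $G_M$ acts trivially on $A$ and has no quotient of order $p$. The statement now follows from the Hochschild--Serre spectral sequence of $1\to G_M\to G_E\to U\to 1$.
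\end{proof}

\section{Cyclotomic pairs which do not lift}
For the fields of Section~\ref{sec:fields} we can now decide the lifting property for all unramified characters at once.

\begin{thm}
\label{thm:all twists}
Let $n\geq 2$ be a divisor of $p-1$, let $s\geq1$, and let $F$ be as in Lemma~\ref{lem:field}. Let $G=G_F(p)$, and let $\theta\colon G\to 1+p\Z_p$ be a character which is unramified as a character of $G_F$. For integers $i,e\geq 1$, the pair $(G,\theta)$ is $(i,e)$-cyclotomic if and only if
\[
i\not=n\qquad\text{or}\qquad\theta^n\equiv\chi^n\pmod{p^{e+1}}.
\]
\end{thm}
\begin{proof}
The group $\Gamma_F$ is dense in $\R$. By Proposition~\ref{prop:inflation}, the pair $(G,\theta)$ is $(i,e)$-cyclotomic if and only if the map
\begin{equation}
\label{eq:reduction}
H^i(E,\Z/p^{e+1}(\theta^i))\longrightarrow H^i(E,\Z/p)
\end{equation}
is surjective for every finite subextension $E$ of $F(p)/F$.

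Such a field $E$ is admissible. Since $[E:F]$ is a power of $p$, we have $[E(\mu_p):E]=n$. The group $\Gamma_E$ is torsion-free and contains $\Gamma_F$ with finite index. The snake lemma for multiplication by $p$ therefore gives
\[
\dim_{\F_p}\Gamma_E/p\Gamma_E=\dim_{\F_p}\Gamma_F/p\Gamma_F=n.
\]

If $i\not=n$, then $n\nmid i$ or $i>n$, and (\ref{eq:reduction}) is surjective by Proposition~\ref{prop:lifting}. If $i=n$ and $\theta^n\equiv\chi^n\pmod{p^{e+1}}$, then $\Z/p^{e+1}(\theta^n)\simeq\mu_{p^{e+1}}^{\otimes n}$, and (\ref{eq:reduction}) is surjective by Theorem~\ref{thm:NR}. In the remaining case we apply Proposition~\ref{prop:obstruction} with $K=F$, $\psi=\theta^n$ and $r=e+1$, taking for $\rho$ the projection of $\Gamma_F$ onto $\Z\tau_1\oplus\cdots\oplus\Z\tau_n$. It shows that (\ref{eq:reduction}) is not surjective for $E=F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
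Take $\theta=1$ in Theorem~\ref{thm:all twists}. By Lemma~\ref{lem:field}(3), the congruence $\chi^n\equiv 1\pmod{p^{e+1}}$ holds if and only if $e<s$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:no twist}]
Let $G$ be the group of Theorem~\ref{thm:main} for $n=2$ and $s=1$. The last step in the proof of Theorem~\ref{thm:all twists} gives a class $\alpha\in H^2(G,\Z/p)$ with $\beta(\alpha)\not=0$. Let $P=G\times\Z_p^i$. Then (1) follows from Lemmas~\ref{lem:product} and~\ref{lem:Zp}, and (2) follows from Lemma~\ref{lem:twist}.
\end{proof}

\begin{rmk}
The full conjecture \cite[Conjecture 14.25]{DF0} also predicts that every mod $p$ class is a sum of corestrictions of cup products of classes of degree 1. For a $(1,1)$-cyclotomic pair all such sums lift modulo $p^2$, so the class $\alpha$ above is not of this form. The failure of lifting is the stronger conclusion. Indeed, let $\theta$ be the projection of $\chi$ to $1+p\Z_p$. Then $\theta^n=\chi^n$, and by Theorem~\ref{thm:all twists} the pair $(G,\theta)$ is $(i,\infty)$-cyclotomic for every $i$. Thus a pair can lift in all degrees although its cohomology is not generated by corestrictions of cup products.
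\end{rmk}

\end{document}
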